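\documentclass[twoside]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\sc Definition}
\newtheorem{example}[theorem]{\sc Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\allowdisplaybreaks

\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\ot}{\otimes}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\PaB}{\mathsf{PaB}}
\newcommand{\tk}{\mathfrak{t}}
\newcommand{\uk}{\mathfrak{u}}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\Ind}{Ind}
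\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Infinitesimal braidings and the Chevalley property]{Infinitesimal braidings and braided tensor categories with the Chevalley property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, in characteristic zero and in terms of the semisimple ones, all braided tensor categories in which tensor products of simple objects are semisimple. No finiteness, growth condition or fiber functor is assumed. Each such category is the quantization of a unique Cartier category, in general not symmetric, and the latter consists of the representations of a prounipotent group in the M\"uger center of a semisimple braided category. The proof combines a Jordan decomposition for braided monoidal structures with a Levi decomposition. We also prove that every pre-Cartier category can be quantized by a Drinfel'd associator, with no commutativity assumption on the infinitesimal braiding. Applications include the classification of all pointed braided tensor categories, a structure theorem for coquasitriangular Hopf algebras whose coradical is a Hopf subalgebra, and a Drinfel'd-Kohno theorem for upper triangular solutions of the quantum Yang-Baxter equation.
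\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a braided monoidal category \cite{JS} the tensor product is commutative up to a coherent natural isomorphism $\sigma$. The double braiding $\sigma^2$ measures how far the category is from being symmetric, and in characteristic zero it can be linearized as long as it is close to the identity. Indeed, by work of Drinfel'd \cite{Dr1,Dr2} and Cartier \cite{Ca}, a symmetric category with a symmetric infinitesimal braiding $t$ has a deformation with braiding $\sigma e^{\hbar t}$ and associativity constraint $\Phi(\hbar t_{12},\hbar t_{23})$, where $\Phi$ is a Drinfel'd associator. Drinfel'd also proved a converse for quasi-Hopf deformations of enveloping algebras. Etingof and Gelaki \cite{EG} removed the formal parameter and classified the braided tensor categories of exponential growth in which $\sigma^2$ is trivial on all pairs of simple objects. In all these results the classical limit is symmetric.

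Infinitesimal braidings on arbitrary braided categories were introduced by Ardizzoni, Bottegoni, Sciandra and Weber \cite{ABSW}, and studied further in \cite{BRS,FGS}. The resulting categories are called pre-Cartier, or Cartier when $t$ commutes with $\sigma$. Two problems are basic to this theory. The first, going back to \cite[Question 2.10]{ABSW}, is the existence of a quantization. Allowing the associativity constraint to move, Esposito, Rivezzi, Schnitzer and Weber \cite{ERSW} solved it for Cartier categories and in case $[t_{12},t_{23}]=0$. They left the general case open, expecting that the exponential formula would not suffice. We show in Theorem~\ref{thm:quant} that it always does. The second problem is the converse one: which braided categories are quantizations, and what is their classical limit?

Our main result, Theorem~\ref{thm:main}, answers the second problem for all braided tensor categories with the Chevalley property, i.e., those in which tensor products of simple objects are semisimple. It states that each of them is of the form
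\[
\Cc\simeq(\Ss^B)_t
\]
for a triple $(\Ss,B,t)$ which is unique up to equivalence. Here $\Ss$ is a semisimple braided tensor category, $B$ is a connected commutative Hopf algebra in the M\"uger center of $\Ss$, and $\Ss^B$ is the category of $B$-comodules in $\Ss$. The subscript denotes quantization along a Cartier structure $t$, which ranges over an explicit vector space. The semisimple category $\Ss$ is arbitrary and is taken as an input. For pointed categories it is known by \cite{JS}, so that the classification becomes completely explicit (Corollary~\ref{cor:pointed}). The closest earlier results are the theorem of \cite{EG}, where the simple objects generate a symmetric category of exponential growth, and the classification by Bontea and Nikshych \cite{BoNi} of the pointed braided tensor categories which are finite and have a fiber functor. In the latter case $B$ is an exterior algebra and no associator appears. For finite symmetric categories with the Chevalley property see \cite{AEG} and, in positive characteristic, \cite[Section 9]{EO}.

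The proof imitates two decompositions of linear algebraic groups. Dequantization in \cite{Dr2,EK,EG} requires the pure braid groups to act unipotently, which is not the case here. We show that their action nevertheless factors canonically into two commuting representations, one of them unipotent, and we apply Drinfel'd's method to this factor alone. This \emph{Jordan decomposition} (Theorem~\ref{thm:jordan}) holds under a hypothesis covering both the Chevalley property and the setting of \cite{EG}. Next we construct a retraction of the classical limit onto its semisimple part (Theorem~\ref{thm:levi}). For representations of an algebraic group this is the \emph{Levi decomposition} of Mostow \cite{Mo}. Our argument does not use Deligne's theorem, and so it also applies to symmetric categories of superexponential growth.\medskip

The rest of this section fixes conventions and collects the identities satisfied by an infinitesimal braiding. Section~\ref{sec:quant} contains the quantization theorem. In Section~\ref{sec:deq} we characterize the quantizations of categories with semisimple double braiding and prove the Jordan decomposition for tensor categories. The Levi decomposition and the classification occupy Section~\ref{sec:chev}. Finally, Section~\ref{sec:hopf} translates the result to coquasitriangular Hopf algebras and to the Yang-Baxter equation.

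\subsection{Preliminaries and notations}
The field $\Bbbk$ is algebraically closed of characteristic zero. Categories and functors are $\Bbbk$-linear and tensor products are bilinear. In a braided monoidal category we write $\unit$ for the unit, $a$ for the associativity constraint (often omitted), $\sigma$ for the braiding and
\[
\Omega_{X,Y}:=\sigma_{Y,X}\circ\sigma_{X,Y}
\]
for the double braiding. An object $T$ is \emph{transparent} if $\Omega_{T,X}=\Id$ for all $X$. The transparent objects of $\Cc$ form its \emph{M\"uger center} $\Cc'$, a symmetric category.

An invertible element $g$ of a finite-dimensional algebra is uniquely a product $g_sg_u$ of commuting semisimple and unipotent elements. This decomposition is respected by algebra maps and by intertwiners. A group of invertible elements is \emph{unipotent} if the elements $g-1$ generate a nilpotent subalgebra.

A \emph{tensor category} \cite{EGNO} is an essentially small abelian rigid monoidal category with finite-dimensional Hom spaces, objects of finite length and $\End(\unit)=\Bbbk$. It may have infinitely many simple objects. Its tensor product is exact and $\unit$ is simple. A \emph{tensor functor} is an exact faithful strong monoidal functor. Functors and natural transformations are tacitly extended to the ind-completion $\Ind\Cc$.

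For a tensor category $\Cc$ let $\Cc_0$ be the tensor subcategory of subquotients of direct sums of tensor products of simple objects. Thus $\Cc$ has the \textbf{Chevalley property} if and only if $\Cc_0$ is semisimple. For $X$ in $\Ind\Cc$ let $\Gamma X$ be the largest subobject of $X$ lying in $\Ind\Cc_0$. Under the Chevalley property it is the socle $\soc X$. For $S,Y$ in $\Cc_0$ we have $\Hom(Y,X\ot S)=\Hom(Y\ot{}^*S,\Gamma X)=\Hom(Y,\Gamma X\ot S)$, whence
\begin{equation}\label{eq:proj}
\Gamma(X\ot S)=\Gamma X\ot S.
\end{equation}
We denote by $I_\Cc$ the injective hull of $\unit$ in $\Ind\Cc$. By rigidity $X\ot I_\Cc$ is injective for every $X$ in $\Cc$. Therefore the inclusion $\soc X\subseteq\soc X\ot I_\Cc$ extends to a monomorphism
\begin{equation}\label{eq:emb}
X\hookrightarrow\soc X\ot T,\qquad\text{where $T\subseteq I_\Cc$ has finite length.}
\end{equation}

\subsection{Pre-Cartier categories}
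On a product $X_1\ot\cdots\ot X_n$ we write $\sigma_m^{\pm1}$ for the positive and negative crossing of the factors in positions $m$ and $m+1$, whichever objects occupy them. For a natural transformation $t\colon\ot\to\ot$ we write $t_m$ for its action on these two factors.

\begin{definition}[\cite{ABSW}]
An \textbf{infinitesimal braiding} on a braided monoidal category $\Mm$ is a natural transformation $t\colon\ot\to\ot$ such that
\begin{equation}\label{eq:inf}
t_{X,Y\ot Z}=t_1+\sigma_1^{-1}t_2\sigma_1,\qquad t_{X\ot Y,Z}=t_2+\sigma_2^{-1}t_1\sigma_2.
\end{equation}
The pair $(\Mm,t)$ is a \textbf{pre-Cartier} category. It is \textbf{Cartier} if moreover $\sigma_{X,Y}t_{X,Y}=t_{Y,X}\sigma_{X,Y}$.
\end{definition}

It follows that $t_{X,\unit}=0=t_{\unit,X}$. On three factors put $t_{13}:=\sigma_1^{-1}t_2\sigma_1$. On $n$ factors and for $i<j$, let $t_{ij}=t_{ji}$ be the morphism $t_{13}$ of the triple $(X_i,\,X_{i+1}\ot\cdots\ot X_{j-1},\,X_j)$, tensored with identities. Let $\tk_n$ be the Lie algebra with generators $t_{ij}=t_{ji}$ and relations
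\begin{equation}\label{eq:DK}
[t_{ij},t_{kl}]=0,\qquad[t_{ij},t_{ik}+t_{jk}]=0
\end{equation}
for distinct indices in $\{1,\dots,n\}$, and let $\hat\tk_n$ be its degree completion. The next lemma is essentially contained in \cite{ABSW} and \cite[Section 4.1]{ERSW}.

\begin{lemma}\label{lem:chords}
Let $(\Mm,t)$ be a pre-Cartier category and let $s_m$ denote the transposition of $m$ and $m+1$.
\begin{enumerate}[i)]
\item If $\{i,j\}\neq\{m,m+1\}$, then $\sigma_m^{\pm1}t_{ij}=t_{s_m(i)s_m(j)}\sigma_m^{\pm1}$. In a Cartier category this holds without exception.
\item Evaluated on two adjacent blocks of factors, $t$ is the sum of the $t_{ij}$ with $i$ in the first block and $j$ in the second.
\item The morphisms $t_{ij}$ satisfy \eqref{eq:DK}.
\end{enumerate}
\end{lemma}

\begin{proof}
Naturality of $\sigma_{X\ot Y,Z}=\sigma_1\sigma_2$ and $\sigma_{X,Y\ot Z}=\sigma_2\sigma_1$ gives $\sigma_2t_1\sigma_2^{-1}=\sigma_1^{-1}t_2\sigma_1$ and $\sigma_2^{-1}t_1\sigma_2=\sigma_1t_2\sigma_1^{-1}$. Naturality of $t_{X,Y\ot Z}$ with respect to $\sigma_2$ reads
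\[
\sigma_2t_1+\sigma_2\sigma_1^{-1}t_2\sigma_1=t_1\sigma_2+\sigma_1^{-1}t_2\sigma_1\sigma_2.
\]
The first and last terms agree, so the other two do. Hence
\[
t_{13}=\sigma_1^{\mp1}t_2\sigma_1^{\pm1}=\sigma_2^{\mp1}t_1\sigma_2^{\pm1}.
\]
Applied to the triples defining the $t_{ij}$, these expressions give i) for $m\in\{i-1,i,j-1,j\}$. For the other values of $m$ it follows from naturality, and the excluded case is the Cartier condition. Statement ii) follows by induction from \eqref{eq:inf} and i).

By i), each relation in \eqref{eq:DK} can be checked after permuting the factors, as long as no two factors joined by one of its generators cross. The first relation thus reduces to $[t_{12},t_{34}]=0$. The second reduces to the claim that $t_{12}+t_{13}+t_{23}$ commutes with its summands. For $t_{12}$ and $t_{23}$ this is the naturality of $t_{X\ot Y,Z}$ and of $t_{X,Y\ot Z}$, and the case of $t_{13}$ follows.
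\end{proof}

\section{Quantization of pre-Cartier categories}\label{sec:quant}

We first recall the relevant notion from \cite{Dr2}. A \textbf{Drinfel'd associator} $\Phi(x,y)$ is the exponential of a Lie series without linear term which satisfies, in $\exp\hat\tk_4$ and $\exp\hat\tk_3$ respectively,
\begin{gather}
\begin{split}
\Phi(t_{12},t_{23}+t_{24})&\,\Phi(t_{13}+t_{23},t_{34})\\
&=\Phi(t_{23},t_{34})\,\Phi(t_{12}+t_{13},t_{24}+t_{34})\,\Phi(t_{12},t_{23}),
\end{split}\label{eq:pent}\\
\Phi(t_{23},t_{13})\,e^{t_{12}+t_{13}}\,\Phi(t_{12},t_{23})=e^{t_{13}}\,\Phi(t_{12},t_{13})\,e^{t_{12}},\label{eq:hex1}\\
\Phi(t_{13},t_{12})^{-1}e^{t_{13}+t_{23}}\,\Phi(t_{12},t_{23})^{-1}=e^{t_{13}}\,\Phi(t_{13},t_{23})^{-1}e^{t_{23}}.\label{eq:hex2}
\end{gather}
Associators with rational coefficients exist by \cite{Dr2}, and we fix one for the whole paper. We write $\Mm[[\hbar]]$ for the category with the objects of $\Mm$ and morphism spaces $\Hom(X,Y)[[\hbar]]$.

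\begin{theorem}\label{thm:quant}
Let $(\Mm,t)$ be any pre-Cartier category. Then $\Mm[[\hbar]]$ is braided monoidal with the undeformed tensor product and unit constraints and with
\[
\tilde a:=a\circ\Phi(\hbar t_{12},\hbar t_{23}),\qquad\tilde\sigma:=\sigma\circ e^{\hbar t}.
\]
\end{theorem}

\begin{proof}
We omit $a$ and absorb $\hbar$ into $t$. By Lemma~\ref{lem:chords}\,iii) the group $\exp\hat\tk_n$ acts on products of $n$ objects. The pentagon axiom follows from \eqref{eq:pent} and Lemma~\ref{lem:chords}\,ii), and the triangle axiom from $t_{X,\unit}=0=t_{\unit,X}$.

The difficulty with the hexagons is that $t_{12}$ need not commute with $\sigma_1$. However, $t_{12}+t_{13}+t_{23}$ is central in $\tk_3$. Hence $[\tk_3,\tk_3]$ lies in the subalgebra generated by $t_{13},t_{23}$, and also in the one generated by $t_{12},t_{13}$. Lemma~\ref{lem:chords}\,i) applies to the first pair for $m=1$ and to the second pair for $m=2$. It follows that
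\[
w\,\sigma_m=\sigma_m\,s_m(w)\qquad\text{for all }w\in\exp[\hat\tk_3,\hat\tk_3]\text{ and }m=1,2,
\]
where $s_m$ permutes the indices. All values of $\Phi$ in \eqref{eq:hex1} and \eqref{eq:hex2} are of this form. The two sides of the first hexagon axiom are therefore
\begin{align*}
\tilde a\,\tilde\sigma_{X,Y\ot Z}\,\tilde a&=\Phi(t_{12},t_{23})\,\sigma_2\sigma_1\,e^{t_{12}+t_{13}}\Phi(t_{12},t_{23})\\
&=\sigma_2\sigma_1\,\Phi(t_{23},t_{13})\,e^{t_{12}+t_{13}}\Phi(t_{12},t_{23}),\\
\tilde\sigma_2\,\tilde a\,\tilde\sigma_1&=\sigma_2e^{t_{23}}\Phi(t_{12},t_{23})\,\sigma_1e^{t_{12}}
=\sigma_2\sigma_1\,e^{t_{13}}\Phi(t_{12},t_{13})\,e^{t_{12}},
\end{align*}
and they agree by \eqref{eq:hex1}. In the same way
\begin{align*}
\tilde a^{-1}\tilde\sigma_{X\ot Y,Z}\,\tilde a^{-1}&=\sigma_1\sigma_2\,\Phi(t_{13},t_{12})^{-1}e^{t_{13}+t_{23}}\Phi(t_{12},t_{23})^{-1},\\
\tilde\sigma_1\,\tilde a^{-1}\tilde\sigma_2&=\sigma_1\sigma_2\,e^{t_{13}}\Phi(t_{13},t_{23})^{-1}e^{t_{23}}
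\end{align*}
agree by \eqref{eq:hex2}.
\end{proof}

Evaluating on the regular module and using \cite[Theorem 2.6]{ABSW} we obtain the algebraic version.

\begin{corollary}
Let $(H,\Rr,\chi)$ be a pre-Cartier quasitriangular bialgebra. Then $H[[\hbar]]$, with its undeformed coproduct, is a topological quasitriangular quasi-bialgebra with re-associator $\Phi(\hbar\chi_{12},\hbar\chi_{23})$ and universal $\Rr$-matrix $\Rr e^{\hbar\chi}$.
\end{corollary}

In the remainder of the paper the formal parameter is specialized.

\begin{definition}
An infinitesimal braiding $t$ is \textbf{nilpotent} if the $t_{ij}$ generate a nilpotent subalgebra of $\End(X_1\ot\cdots\ot X_n)$ for all objects $X_1,\dots,X_n$. Then we may set $\hbar=1$ in Theorem~\ref{thm:quant}. The resulting braided monoidal category is the \textbf{quantization} $\Mm_t$. An infinitesimal braiding on a tensor category is \textbf{radical} if it vanishes on all pairs of simple objects.
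\end{definition}

A radical $t$ is nilpotent, since each $t_{ij}$ strictly lowers the filtration induced by composition series of the factors.

\section{Dequantization and Jordan decomposition}\label{sec:deq}

In this section all Hom spaces are finite-dimensional. We first determine which braided categories are quantizations of a category with semisimple double braiding, and then verify the criterion for a large class of tensor categories.

\subsection{The unipotent part of a braided structure}
Let $\PaB(n)$ be the groupoid of parenthesized braids. Its objects are the parenthesized words in which each of the letters $1,\dots,n$ occurs once, and its morphisms are the braids joining equal letters. The automorphism group $P(p)$ of a word $p$ is the pure braid group $P_n$. We write $\alpha\colon(12)3\to1(23)$ for the trivial braid and $\tau\colon12\to21$ for the positive crossing.

A \emph{substitution} is a composite of three kinds of operations: renaming the letters, replacing a letter by a word in new letters, and inserting everything in place of one letter of another word. Substitutions act on braids by cabling and adding straight strands. They act on the $\tk_n$, where replacing $i$ by a word sends $t_{ij}$ to the sum of the $t_{lj}$ over the letters $l$ of that word. They also act on natural transformations between iterated tensor products, by evaluating on tensor products and tensoring with identities. We use the following facts, see \cite{Dr2}, \cite{BN} and \cite[Theorems 6.2.4 and 10.2.9]{Fr}.
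\begin{enumerate}[(F1)]
\item The morphisms $\alpha,\tau$ satisfy the pentagon and hexagon axioms. Together with their inverses they generate all morphisms under substitution and composition. For objects $X_1,\dots,X_n$ of a braided monoidal category there is a functor $\rho$ on $\PaB(n)$ sending $p$ to the corresponding tensor product $p(X)$. It is natural in the $X_i$, commutes with substitutions, and $\rho(\alpha)=a$, $\rho(\tau)=\sigma$.
\item There are functors $Z\colon\PaB(n)\to\exp\hat\tk_n$ commuting with substitutions such that $Z(\alpha)=\Phi(t_{12},t_{23})$ and $Z(\tau)=e^{t_{12}}$. For each $p$, the map $Z\colon P(p)\to\exp\hat\tk_n$ is the prounipotent completion. That is, its image is Zariski dense and every homomorphism from $P(p)$ to a unipotent algebraic group extends to an algebraic homomorphism on $\exp\hat\tk_n$.
\end{enumerate}

Call a pure braid a \textbf{clasp} if it is conjugate in $\PaB(n)$ to a substitution of the full twist $\tau^2\colon12\to12$. For a clasp $\beta$, the morphism $\rho(\beta)$ is conjugate to some $\Id\ot\Omega_{Y,Y'}\ot\Id$. Clasps are stable under conjugation and substitution. They generate $P(p)$, because the standard generators $x_{ij}$ of $P_n$ are clasps.

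\begin{definition}\label{def:jordan}
A braided monoidal category \textbf{admits a Jordan decomposition} if, for every word $p$ and all objects $X_1,\dots,X_n$, there is a homomorphism $\nu\colon P(p)\to\Aut(p(X))$ with unipotent image such that
\[
\nu(\beta)=\rho(\beta)_u\qquad\text{for every clasp }\beta.
\]
\end{definition}

Such a $\nu$ is unique, and it suffices to construct it for one word of each length.

\begin{theorem}\label{thm:deq}
The assignment $(\Dd,t)\mapsto\Dd_t$ is a bijection between
\begin{enumerate}[i)]
\item Cartier categories with semisimple double braiding and nilpotent $t$;
\item braided monoidal categories admitting a Jordan decomposition.
\end{enumerate}
If $\Omega$ is the double braiding of $\Dd_t$, then $t=\frac12\log\Omega_u$ and the double braiding of $\Dd$ is $\Omega_s$. Moreover, the braided strong monoidal functors $\Dd_t\to\tilde\Dd_{\tilde t}$ are exactly the braided strong monoidal functors $\Dd\to\tilde\Dd$ carrying $t$ to $\tilde t$.
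\end{theorem}

\begin{proof}
Let $(\Dd,t)$ be as in i), and let $\rho^0$ and $\rho$ be the functors of (F1) for $\Dd$ and $\Dd_t$. Let $\pi_p\colon\exp\hat\tk_n\to\Aut(p(X))$ be the representation in which $t_{ij}$ joins the positions of the letters $i$ and $j$. By Lemma~\ref{lem:chords}, $\pi$ commutes with substitutions and
\begin{equation}\label{eq:inter}
\rho^0(\beta)\,\pi_p(g)=\pi_{p'}(g)\,\rho^0(\beta)\qquad\text{for all }\beta\colon p\to p'.
\end{equation}
Consequently the right-hand side of
\begin{equation}\label{eq:factor}
\rho(\beta)=\rho^0(\beta)\,\pi_p(Z\beta)
\end{equation}
is a functor commuting with substitutions. The equality holds for $\alpha$ and $\tau$, hence always. If $\beta$ is a clasp, the two factors commute, the first is semisimple and the second is unipotent. So $\Dd_t$ admits a Jordan decomposition, with $\nu=\pi_p\circ Z$. By density $\nu$ determines $\pi$, and hence also $t$ and $\rho^0$. This proves injectivity, and the case $\beta=\tau^2$ gives the stated formulas.

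Conversely, suppose that $\Cc$ admits a Jordan decomposition. By (F2) there are unique algebraic homomorphisms $\pi_p\colon\exp\hat\tk_n\to\Aut(p(X))$ with $\nu=\pi_p\circ Z$, and their images are unipotent. We claim that $\pi$ is natural in the $X_i$, commutes with substitutions, and satisfies
\begin{equation}\label{eq:conj}
\rho(\beta)\,\pi_p(g)\,\rho(\beta)^{-1}=\pi_{p'}\big(Z(\beta)\,g\,Z(\beta)^{-1}\big)\qquad\text{for all }\beta\colon p\to p'.
\end{equation}
Each of these identities holds on a closed subgroup of elements $g$, so it suffices to check it for $g=Z(\gamma)$ with $\gamma$ a clasp. In that case $\pi_p(g)=\rho(\gamma)_u$, and the identity follows by taking unipotent parts in the corresponding identity for $\rho(\gamma)$.

Now define $\rho^0$ by \eqref{eq:factor}. Then \eqref{eq:conj} turns into \eqref{eq:inter}. For composable $\beta\colon p\to p'$ and $\beta'$ we get
\begin{align*}
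\rho^0(\beta')\rho^0(\beta)&=\rho(\beta')\,\rho^0(\beta)\,\pi_p(Z\beta')^{-1}\\
&=\rho(\beta'\beta)\,\pi_p(Z\beta)^{-1}\pi_p(Z\beta')^{-1}=\rho^0(\beta'\beta).
\end{align*}
Thus $\rho^0$ is a functor, natural in the $X_i$ and commuting with substitutions. By (F1), $a^0:=\rho^0(\alpha)$ and $\sigma^0:=\rho^0(\tau)$ satisfy the pentagon and hexagon axioms. If $n=3$ and $X_2=\unit$, then $\nu(x_{12})=\nu(x_{23})=\Id$. In this case $\pi_p$ has abelian image and so kills $\Phi(t_{12},t_{23})$. Hence $a^0_{X,\unit,Y}=a_{X,\unit,Y}$, and the triangle axiom holds. We obtain a braided monoidal category $\Dd$ with the same underlying category, tensor product and unit constraints as $\Cc$. Its double braiding is $\rho^0(\tau^2)=\Omega\,\Omega_u^{-1}=\Omega_s$.

Let $t:=d\pi_p(t_{12})$ for the word $p=12$. It commutes with $\sigma^0$ by \eqref{eq:inter}. Compatibility with substitutions and \eqref{eq:inter} show that the morphisms $t_{ij}$ built from $t$ in $\Dd$ are the $d\pi_p(t_{ij})$. They also show that $t_{X,Y\ot Z}$ and $t_{X\ot Y,Z}$ are the images of $t_{12}+t_{13}$ and $t_{13}+t_{23}$, which is \eqref{eq:inf}. So $(\Dd,t)$ is Cartier, $t$ is nilpotent, and $\Dd_t=\Cc$ by \eqref{eq:factor}.

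Finally, a braided strong monoidal functor $\Dd_t\to\tilde\Dd_{\tilde t}$ intertwines the functors $\rho$. Being linear it preserves unipotent parts, so it intertwines $\nu$, $\pi$ and $\rho^0$ as well. The opposite implication is clear from the definition of $\Dd_t$.
\end{proof}

\begin{example}\label{exa:fail}
A Jordan decomposition need not exist. Let $V$ be the two-dimensional module of quantum $\mathfrak{sl}_2$ at $q^2=-1$. Then $\sigma_{V,V}=q^{1/2}+q^{-1/2}e$, where $e\neq0$ satisfies the Temperley-Lieb relations $e^2=0$ and $e_1e_2e_1=e_1$. The unipotent part of $\Omega_{V,V}$ is $1+2q^{-1}e$. Since $e_1e_2$ is a non-zero idempotent, the image of $\nu$ on $V^{\ot3}$ could not be unipotent.
\end{example}

\subsection{Jordan decomposition of tensor categories}

The classical limits we are going to find are of the following kind.

\begin{definition}
A braided tensor category $\Dd$ is \textbf{relatively semisimple} if the injective hull $I_\Dd$ of the unit is transparent.
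\end{definition}

Semisimple braided tensor categories are relatively semisimple, and so are symmetric ones.

\begin{lemma}\label{lem:ss}
In a relatively semisimple category all $\Omega_{X,Y}$ are semisimple.
\end{lemma}

\begin{proof}
The Drinfel'd isomorphism $u_X\colon X\to X^{**}$ satisfies $u_X\ot u_Y=u_{X\ot Y}\Omega_{X,Y}$, see \cite[Sections 8.9 and 8.10]{EGNO}. Let $\bar u$ be the Drinfel'd isomorphism of the reversed braiding. Then $\vartheta:=u^{-1}\bar u$ is an automorphism of the identity functor with
\[
\vartheta_{X\ot Y}=(\vartheta_X\ot\vartheta_Y)\,\Omega_{X,Y}^2,
\]
and $\vartheta_T=\Id$ for transparent $T$. By \eqref{eq:emb}, $\vartheta_X$ is a restriction of $\vartheta_{\soc X}\ot\Id_T$, so it is semisimple. Thus $\Omega_{X,Y}^2$ is a product of commuting semisimple automorphisms. In characteristic zero it follows that $\Omega_{X,Y}$ is semisimple.
\end{proof}

The next lemma ensures that duals survive quantization and dequantization along a radical infinitesimal braiding.

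\begin{lemma}\label{lem:rigid}
Let $\Cc$ be a tensor category and let $\tilde a$ be a second associativity constraint for the same tensor product and unit constraints. If $\tilde a=a$ on all triples of simple objects, then $\Cc$ is also rigid for $\tilde a$.
\end{lemma}

\begin{proof}
Form the two zigzag composites $z_X\in\End(X)$ and $w_X\in\End(X^*)$ from the old evaluation and coevaluation, using $\tilde a$. They are natural in $X$ and equal to the identity for simple $X$, so they are invertible by induction on the length. Replace $\mathrm{coev}_X$ by $(z_X^{-1}\ot\Id)\mathrm{coev}_X$. The zigzags become $\Id_X$ and $w_X\circ(z_X^{-1})^*$. In any monoidal category, if one zigzag is the identity then the other is idempotent. Being invertible, it is the identity too. Right duals are treated likewise.
\end{proof}

The following observation is what ties extensions to the M\"uger center. For finite-dimensional pointed Hopf algebras it corresponds to a result of \cite{BoNi}.

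\begin{lemma}\label{lem:transp}
Let $\Cc$ be a braided tensor category such that $\Cc_0$ is relatively semisimple. Then all composition factors of $I_\Cc$ lie in the M\"uger center $(\Cc_0)'$ of $\Cc_0$.
\end{lemma}

\begin{proof}
Let $\unit\subseteq X\subset X'\subseteq I_\Cc$ have finite length, with $L=X'/X$ simple. This extension does not split, so $\Ext^1(L,T)\neq0$ for some composition factor $T$ of $X$. By induction on the length it suffices to prove the following: if $0\to T\to E\to L\to0$ is a non-split extension of simple objects and $T$ is in $(\Cc_0)'$, then so is $L$.

If $E$ is in $\Cc_0$, then it embeds in $T\ot I_{\Cc_0}$ by \eqref{eq:emb}, and we are done. Otherwise $\Gamma E=T$. Let $S$ be in $\Cc_0$. The endomorphism $\Omega_{E,S}-\Id$ kills $T\ot S$, so its image is a quotient of $L\ot S$ and belongs to $\Cc_0$. By \eqref{eq:proj} this image lies in $\Gamma(E\ot S)=T\ot S$. Hence the induced endomorphism $\Omega_{L,S}-\Id$ of $L\ot S$ is zero.
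\end{proof}

We can now prove the main theorem of this section.

\begin{theorem}[Jordan decomposition]\label{thm:jordan}
For a braided tensor category $\Cc$ the following are equivalent.
\begin{enumerate}[i)]
\item The subcategory $\Cc_0$ is relatively semisimple.
\item $\Cc=\Dd_t$ for a relatively semisimple braided tensor category $\Dd$ and a radical Cartier structure $t$ on $\Dd$.
\end{enumerate}
In this case the pair $(\Dd,t)$ is unique, and $\Cc_0=\Dd_0$ as braided categories.
\end{theorem}

\begin{proof}
Assume ii). By Lemma~\ref{lem:chords}\,ii) and naturality, $t$ vanishes on $\Dd_0$. So $\Cc_0=\Dd_0$ as braided categories. The object $I_{\Dd_0}$ has socle $\unit$, hence embeds in $I_\Dd$ and is transparent. This gives i). Uniqueness follows from Lemma~\ref{lem:ss} and Theorem~\ref{thm:deq}.

Assume i). We show that $\Cc$ admits a Jordan decomposition, omitting brackets. By \eqref{eq:emb} and Lemma~\ref{lem:transp}, any given objects $X_1,\dots,X_n$ embed as $X_i\subseteq S_i\ot T_i$, where $S_i$ is in $\Cc_0$ and the composition factors of $T_i$ are in $(\Cc_0)'$. Consider the representation $\rho$ of $P_{2n}$ on
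\[
W:=S_1\ot\cdots\ot S_n\ot T_1\ot\cdots\ot T_n.
\]
Let $\iota\colon P_n\to P_{2n}$ be the inclusion on the first $n$ strands, and let $K$ be the kernel of the map $P_{2n}\to P_n$ forgetting the last $n$ strands. The group $K$ is generated by the $x_{lm}$ with $l<m$ and $m>n$, and the classes of all the $x_{lm}$ form a basis of the abelianization of $P_{2n}$, see \cite[Section 1.3]{KT}. So $K/[K,K]$ embeds in this abelianization. In particular, conjugation by $P_{2n}$ is trivial on $K/[K,K]$, a property familiar from \cite{FR}.

\emph{Step 1: $\rho(K)$ is unipotent.} Composition series of the $T_i$ induce a filtration of $W$ which is stable under $P_{2n}$. On its quotients the $T_i$ are replaced by objects of $(\Cc_0)'$, so the generators of $K$ act trivially there. Hence the algebra $J$ generated by the elements $\rho(k)-1$, $k\in K$, is nilpotent.

\emph{Step 2: $\rho(\iota P_n)$ commutes with $\rho(K)$.} Let $\beta\in P_n$ be a clasp and $g:=\rho(\iota\beta)$. By Lemma~\ref{lem:ss} applied to $\Cc_0$, the element $g$ is semisimple. Therefore conjugation by $g$ is a semisimple operator on $\End(W)$, and it preserves $J$ because $K$ is normal. The map $k\mapsto\rho(k)-1$ is a homomorphism from $K$ to the abelian group $J/J^2$, and its image spans $J/J^2$. Since $\iota\beta$ acts trivially on $K/[K,K]$, conjugation by $g$ is trivial on $J/J^2$, and hence on all $J^r/J^{r+1}$. It is thus both semisimple and unipotent on $J$, so it is the identity. As clasps generate $P_n$, the claim follows.

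\emph{Step 3: construction of $\nu$.} Identify $(S_1\ot T_1)\ot\cdots\ot(S_n\ot T_n)$ with $W$ by a braid in which no two of the $S_i$ cross. A pure braid $\beta\in P_n$ then acts by $\rho(d\beta)$, where $d\colon P_n\to P_{2n}$ doubles all strands and conjugates by the chosen braid. Forgetting the last $n$ strands of $d\beta$ returns $\beta$, so
\[
\nu(\beta):=\rho(\iota\beta)^{-1}\rho(d\beta)\in\rho(K).
\]
By Step 2, $\nu$ is a homomorphism, and by Step 1 its image is unipotent. For a clasp $\beta$, the equation $\rho(d\beta)=\rho(\iota\beta)\nu(\beta)$ is a decomposition into commuting semisimple and unipotent factors. Thus $\nu(\beta)=\rho(d\beta)_u$. The subobject $X_1\ot\cdots\ot X_n$ is stable under $P_n$, hence under these unipotent parts, hence under $\nu(P_n)$. The restriction of $\nu$ to it is as required in Definition~\ref{def:jordan}.

\emph{Step 4: the classical limit.} Theorem~\ref{thm:deq} gives $\Cc=\Dd_t$ with $t=\frac12\log\Omega_u$. By Lemma~\ref{lem:ss}, $t$ vanishes on $\Cc_0$. So $\Dd$ is a tensor category by Lemma~\ref{lem:rigid}, and $t$ is radical. Let $T\subseteq I_\Dd=I_\Cc$ have finite length and let $X$ be any object. By Lemma~\ref{lem:transp} the automorphism $\Omega_{T,X}$ is unipotent. Its semisimple part, which is the double braiding in $\Dd$, is therefore the identity. Hence $\Dd$ is relatively semisimple.
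\end{proof}

\begin{remark}
If $\Cc_0$ is symmetric, then every $\Omega_{X,Y}$ is unipotent and $\Dd$ is symmetric. This is the case treated in \cite[Section 2]{EG}, where $\nu=\rho$ and Steps 2 and 3 are not needed.
\end{remark}

\section{Categories with the Chevalley property}\label{sec:chev}

Theorem~\ref{thm:jordan} applies whenever $\Cc_0$ is semisimple. To obtain a classification it remains to describe the possible classical limits $\Dd$ and their radical Cartier structures.

\subsection{Levi decomposition}
Let $\Ss$ be a semisimple braided tensor category. A bialgebra $B$ in $\Ind\Ss'$ is \emph{connected} if $B^+:=\ker\varepsilon$ is the union of the kernels of the iterated reduced coproducts. Equivalently, every simple $B$-comodule in $\Ss$ has trivial coaction. A connected bialgebra has an antipode. When $B$ is also commutative, we regard it as the function algebra of a prounipotent group in $\Ss'$.

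For such a $B$, let $\Ss^B$ be the category of right $B$-comodules in $\Ss$. Since $B$ is commutative and transparent, the braiding of $\Ss$ is colinear and $\Ss^B$ is a braided tensor category. Its semisimple objects are the trivial comodules, so $(\Ss^B)_0=\Ss$. The regular comodule $B$ is injective with socle $\unit$. Hence $\Ss^B$ is relatively semisimple and has the Chevalley property.

To prove the converse, we fix in this subsection a relatively semisimple $\Dd$ with the Chevalley property, and we put $\Ss:=\Dd_0$ and $I:=I_\Dd$. All algebras below are commutative algebras in the symmetric category $\Ind\Dd'$. The next lemma uses Deligne's splitting algebra \cite[Section 7]{De90}. The point is to control its socle, which we do as in the classical proof that adjoining a primitive to a differential ring creates no new constants.

\begin{lemma}\label{lem:adjoin}
Let $\unit\subseteq A\subset E\subseteq I$, with $L:=E/A$ simple, and let $A$ be an algebra with unit $\unit\subseteq A$. There is an algebra $A[E]$ containing $E$, with $A$ as a subalgebra, such that:
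\begin{enumerate}[i)]
\item every morphism from $E$ to an algebra whose restriction to $A$ is an algebra map extends to an algebra map on $A[E]$;
\item $\soc A[E]=\unit$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be the pushout of the inclusion of free $A$-modules $A\ot A\subset A\ot E$ along the multiplication $A\ot A\to A$. It is an extension of $A$-modules
\[
0\to A\to N\to A\ot L\to0,
\]
and $E$ is identified with the preimage of $\unit\ot L$. By \eqref{eq:proj} we have $\soc(A\ot L)=\unit\ot L$, whence $\soc N=\soc E=\unit$.

Let $e\colon\unit\to N$ be given by the unit of $A$ and put $A[E]:=\Sym_A(N)/(e-1)$. This is the colimit of the objects $A_n:=\Sym^n_A(N)$ under multiplication by $e$. A morphism as in i) induces an $A$-linear map on $N$ sending $e$ to the unit, and hence an algebra map on $A[E]$.

For any $A$-module $M$, the object $M\ot_AN$ is the pushout of $M\ot A\subset M\ot E$ along the action. So it is an extension of $M\ot L$ by $M$, naturally in $M$. It follows that the $n$-th tensor power of $N$ over $A$ has a filtration, stable under permutations, with associated graded $A\ot(\unit\oplus L)^{\ot n}$. Taking coinvariants under the symmetric group is exact in characteristic zero. Thus the maps $A_{n-1}\to A_n$ are monomorphisms and
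\[
A_0=A,\qquad A_1=N,\qquad A_n/A_{n-1}\cong A\ot\Sym^nL.
\]
The projection $N\to A\ot L$ kills $e$, so it extends to an $A$-linear derivation $\partial\colon A[E]\to A[E]\ot L$ with $\partial A_n\subseteq A_{n-1}\ot L$. On the associated graded, $\partial$ is induced by the de Rham differential $\Sym^nL\to\Sym^{n-1}L\ot L$. For $n\geq1$ the latter is a monomorphism, since its composite with the multiplication is $n\cdot\Id$.

We prove $\soc A_n=\unit$ by induction, the cases $n=0,1$ being known. Let $n\geq2$ and let $Y\subseteq A_n$ be simple. By \eqref{eq:proj},
\[
\partial Y\subseteq\soc(A_{n-1}\ot L)=\unit\ot L\subseteq A_{n-2}\ot L.
\]
So the image of $Y$ in $A_n/A_{n-1}$ is killed by a monomorphism. Hence $Y\subseteq A_{n-1}$ and $Y=\unit$.
\end{proof}

\begin{proposition}\label{prop:alg}
The object $I$ has a structure of commutative algebra with unit $\unit\subseteq I$. Any two such structures are isomorphic.
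\end{proposition}

\begin{proof}
Consider the subobjects $\unit\subseteq A\subseteq I$ equipped with an algebra structure with this unit, ordered by inclusion of subalgebras. By Zorn's lemma there is a maximal one. If $A\neq I$, choose $E$ as in Lemma~\ref{lem:adjoin}. Since $I$ is injective, $E\subseteq I$ extends to a morphism $A[E]\to I$. This is a monomorphism because it is one on the socle, which contradicts maximality. So $A=I$.

Let $I_1,I_2$ be two algebra structures on $I$. Choose a maximal pair consisting of a subalgebra $A\subseteq I_1$ and an algebra map $f\colon A\to I_2$. If $A\neq I_1$, choose $E$ as before. By Lemma~\ref{lem:adjoin}, the inclusion $E\subseteq I_1$ extends to an embedding of algebras $A[E]\hookrightarrow I_1$. By injectivity of $I_2$, the map $f$ extends to $E$, and then to an algebra map $A[E]\to I_2$. This contradicts maximality. Thus $f$ is defined on $I_1$. It is a morphism between injective hulls of $\unit$ which is the identity on $\unit$, hence an isomorphism.
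\end{proof}

A \emph{retraction} of $\Dd$ is a braided tensor functor $F\colon\Dd\to\Ss$ together with a monoidal isomorphism $F|_\Ss\cong\Id$.

\begin{theorem}[Levi decomposition]\label{thm:levi}
Let $\Dd$ be a relatively semisimple braided tensor category with the Chevalley property and let $\Ss=\Dd_0$. Then $\Dd$ has a retraction, unique up to isomorphism. It lifts to a braided tensor equivalence $\Dd\simeq\Ss^B$, where $B$ is a connected commutative Hopf algebra in $\Ind\Ss'$.

Moreover, every braided tensor equivalence $\Ss^B\to\tilde\Ss^{\tilde B}$ is isomorphic to the one induced by a braided tensor equivalence $\Psi\colon\Ss\to\tilde\Ss$ and a Hopf algebra isomorphism $\Psi(B)\cong\tilde B$.
\end{theorem}

\begin{proof}
Give $I$ an algebra structure and put $F(X):=\soc(X\ot I)$. By \eqref{eq:proj}, $F(S)=S$ for $S$ in $\Ss$. All objects $X\ot I$ are injective, so short exact sequences of $\Dd$ split after tensoring with $I$. Hence $F$ is exact. It therefore preserves lengths, is faithful and takes values in $\Ss$. By the Chevalley property, $F(X)\ot F(Y)$ is semisimple. So the multiplication of $I$ induces morphisms $F(X)\ot F(Y)\to F(X\ot Y)$, and they make $F$ lax braided monoidal because $I$ is commutative and transparent. They are invertible for simple $X$ and $Y$, and then in general by exactness. Thus $F$ is a retraction.

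Now let $F$ be any retraction, extended to ind-objects, and let $G$ be its right adjoint. It is lax braided monoidal and commutes with filtered colimits. In particular $A:=G(\unit)$ is a commutative algebra, and it is injective because $F$ is exact and $\Ss$ is semisimple. The functor $\soc\circ\,G$ is right adjoint to $F|_\Ss\cong\Id$, so it is monoidally isomorphic to the identity. Hence $\soc A=\unit$ and $A\cong I$. By rigidity the canonical morphisms $X\ot G(M)\to G(FX\ot M)$ are invertible. They give isomorphisms of lax monoidal functors
\[
GF(X)\cong X\ot A,\qquad G(M)\cong M\ot A\qquad(X\in\Ind\Dd,\ M\in\Ind\Ss).
\]
Applying $\soc$ to the first one we find $F\cong\soc(-\ot A)$ as retractions. Uniqueness now follows from Proposition~\ref{prop:alg}.

The equivalence is obtained by the usual reconstruction argument, cf. \cite[Section 8]{De90} and \cite[Section 9.4]{Maj}. Being exact and faithful, $F$ is comonadic by Beck's theorem. The comonad is $FG\cong-\ot B$, where $B:=F(A)$ is a commutative algebra. It is transparent, as it is the direct sum of the composition factors of $I$. The adjunction is one of $\Ss$-module functors, so the comonad structure comes from a coalgebra structure on $B$. The adjunction is also monoidal, so $B$ is a bialgebra and the comparison equivalence $\Dd\to\Ss^B$ is braided monoidal. It sends the objects of $\Ss$ to trivial comodules, so $B$ is connected.

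Finally, an equivalence $\Ss^B\to\tilde\Ss^{\tilde B}$ restricts to an equivalence $\Psi$ on semisimple objects. After identifying $\Ss$ with $\tilde\Ss$ through $\Psi$, the two forgetful functors become retractions of $\Ss^B$. They are isomorphic by the above, and the bialgebras reconstructed from them are $B$ and $\tilde B$. This gives the required isomorphism.
\end{proof}

\subsection{The classification}
We next describe the radical Cartier structures on $\Ss^B$. As $B$ is transparent, a tensor factor $B$ can be moved past any other factor in only one way. We may therefore use Sweedler's notation $b_1\ot b_2$ and $x_0\ot x_1$ for the coproduct and the coactions, as a shorthand for morphisms in $\Ind\Ss$. Let $Q:=B^+/(B^+)^2$. We regard morphisms defined on $Q$ as defined on $B$ through the canonical projection. In this way they correspond to $\varepsilon$-derivations.

\begin{definition}
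An \textbf{invariant pair} for $(\Ss,B)$ consists of a symmetric morphism $\kappa\colon Q\ot Q\to\unit$ and of morphisms $\delta\colon Q\ot S\to S$, natural in $S\in\Ss$, such that
\begin{gather}
\delta(b\ot(s\ot s'))=\delta(b\ot s)\ot s'+s\ot\delta(b\ot s'),\label{eq:inv0}\\
\delta(b_1\ot s)\ot b_2=\delta(b_2\ot s)\ot b_1,\label{eq:inv1}\\
\kappa(b_1\ot c_1)\,b_2c_2-b_1c_1\,\kappa(b_2\ot c_2)=b_1\,\delta(b_2\ot c)+\delta(c_2\ot b)\,c_1.\label{eq:inv2}
\end{gather}
Here $b,c$ stand for factors $B$ and $s,s'$ for objects of $\Ss$. In \eqref{eq:inv2}, $\delta$ is evaluated on the object underlying $B$.
\end{definition}

The conditions are linear, so the invariant pairs form a vector space.

\begin{proposition}\label{prop:pairs}
Radical Cartier structures on $\Ss^B$ correspond bijectively to invariant pairs, through
\begin{equation}\label{eq:t}
t(x\ot y)=x_0\ot y_0\,\kappa(x_1\ot y_1)+x_0\ot\delta(x_1\ot y)+\delta(y_1\ot x)\ot y_0.
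\end{equation}
\end{proposition}

\begin{proof}
Given $t$, set $\kappa:=(\varepsilon\ot\varepsilon)t_{B,B}$ and $\delta:=(\varepsilon\ot\Id)t_{B,S}$, where $B$ is the regular comodule and $S$ a trivial one. Naturality of $t$ with respect to the multiplication of $B$, together with \eqref{eq:inf}, shows that $\kappa$ and $\delta$ are $\varepsilon$-derivations in their arguments $B$. The Cartier condition makes $\kappa$ symmetric, and \eqref{eq:inf} gives \eqref{eq:inv0}. For a comodule $X$ let $\underline X$ be the underlying trivial comodule. The coaction $X\to\underline X\ot B$ is colinear and is split in $\Ind\Ss$ by $\varepsilon$. On $(\underline X\ot B)\ot(\underline Y\ot B)$ we have $t=t_{13}+t_{24}+t_{23}+t_{14}$, with $t_{13}=0$ since $t$ is radical. By naturality the three remaining terms give the three terms of \eqref{eq:t}.

Conversely, let $\kappa$ be symmetric and let $\delta$ satisfy \eqref{eq:inv0}. Then \eqref{eq:t} defines morphisms in $\Ss$ which are natural in the comodules $X,Y$ and vanish on pairs of trivial comodules. They commute with $\sigma$ because $\kappa$ is symmetric and $B$ is transparent. They satisfy \eqref{eq:inf} by \eqref{eq:inv0} and the derivation property. Since $\delta$ vanishes on $\unit$, naturality gives $\varepsilon\,\delta(b\ot c)=0$, so $\kappa$ and $\delta$ are recovered from $t$ as above.

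It remains to see when \eqref{eq:t} is colinear. By naturality and \eqref{eq:inv0}, the coaction sends $\delta(b\ot y)$ to $\delta(b\ot y_0)\ot y_1+y_0\ot\delta(b\ot y_1)$. Hence $t$ followed by the coaction is
\begin{multline*}
x_0\ot y_0\ot\big(x_1y_1\,\kappa(x_2\ot y_2)+x_1\,\delta(x_2\ot y_1)+\delta(y_2\ot x_1)\,y_1\big)\\
+x_0\ot\delta(x_2\ot y_0)\ot x_1y_1+\delta(y_2\ot x_0)\ot y_0\ot x_1y_1,
\end{multline*}
whereas the coaction followed by $t\ot\Id$ is
\[
x_0\ot y_0\ot\kappa(x_1\ot y_1)\,x_2y_2+x_0\ot\delta(x_1\ot y_0)\ot x_2y_1+\delta(y_1\ot x_0)\ot y_0\ot x_1y_2.
\]
These agree if \eqref{eq:inv1} and \eqref{eq:inv2} hold. If they agree, we obtain \eqref{eq:inv1} from $(X,Y)=(B,S)$, and then \eqref{eq:inv2} from $(X,Y)=(B,B)$, by applying $\varepsilon$ to the regular comodules.
\end{proof}

For an invariant pair we put $\Cc(\Ss,B,\kappa,\delta):=(\Ss^B)_t$ with $t$ as in \eqref{eq:t}. Two quadruples are \emph{equivalent} if there are a braided tensor equivalence $\Psi\colon\Ss\to\tilde\Ss$ and a Hopf algebra isomorphism $\Psi(B)\cong\tilde B$ which carry $(\kappa,\delta)$ to $(\tilde\kappa,\tilde\delta)$. We arrive at the main result of the paper.

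\begin{theorem}\label{thm:main}
The assignment $(\Ss,B,\kappa,\delta)\mapsto\Cc(\Ss,B,\kappa,\delta)$ induces a bijection between
\begin{enumerate}[i)]
\item equivalence classes of quadruples consisting of a semisimple braided tensor category $\Ss$, a connected commutative Hopf algebra $B$ in $\Ind\Ss'$ and an invariant pair $(\kappa,\delta)$;
\item braided tensor equivalence classes of braided tensor categories with the Chevalley property.
\end{enumerate}
The category $\Cc(\Ss,B,\kappa,\delta)$ is symmetric if and only if $\Ss$ is symmetric and $(\kappa,\delta)=0$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:pairs}, Theorem~\ref{thm:quant} and Lemma~\ref{lem:rigid}, each $\Cc(\Ss,B,\kappa,\delta)$ is a braided tensor category. It has the Chevalley property, because this depends only on the abelian category and the functor $\ot$.

Let $\Cc$ have the Chevalley property. Theorem~\ref{thm:jordan} gives $\Cc=\Dd_t$, where $\Dd$ is relatively semisimple and again has the Chevalley property. By Theorem~\ref{thm:levi} we have $\Dd\simeq\Ss^B$, and $t$ comes from an invariant pair by Proposition~\ref{prop:pairs}. So the assignment is surjective.

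By Lemma~\ref{lem:ss} and Theorem~\ref{thm:deq}, a braided tensor equivalence $(\Ss^B)_t\to(\tilde\Ss^{\tilde B})_{\tilde t}$ is the same as a braided tensor equivalence $\Ss^B\to\tilde\Ss^{\tilde B}$ carrying $t$ to $\tilde t$. By Theorem~\ref{thm:levi}, one exists if and only if the quadruples are equivalent. The last assertion holds because $\Omega_s$ is the double braiding of $\Ss$ and $\Omega_u=e^{2t}$.
\end{proof}

Example~\ref{exa:fail} shows that a description of this kind cannot hold for all braided tensor categories.

\subsection{Special cases}
When $\Ss'$ consists of super vector spaces with additional structure, $B$ is the function algebra of a prounipotent supergroup. In characteristic zero it is determined by its Lie superalgebra $\uk=Q^*$, which can be any pronilpotent one. We denote the completed tensor product by $\hat\ot$.

If $\Ss$ is a fusion category, then $\Ss'\simeq\mathrm{Rep}(G,z)$ by \cite{De02}. This is the category of super representations of a finite group $G$ on which a central element $z$ with $z^2=1$ acts by the parity.

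\begin{corollary}\label{cor:fusion}
Braided tensor categories with the Chevalley property and finitely many simple objects are classified by the triples $(\Ss,\uk,\kappa)$, up to equivalence, where
\begin{itemize}
\item $\Ss$ is a braided fusion category, with M\"uger center $\mathrm{Rep}(G,z)$;
\item $\uk$ is a pronilpotent Lie superalgebra on which $G$ acts, with $z$ acting by the parity;
\item $\kappa\in\uk\,\hat\ot\,\uk$ is supersymmetric and invariant under $G$ and $\uk$.
\end{itemize}
\end{corollary}

\begin{proof}
If $\delta=0$, then \eqref{eq:inv2} is the invariance of $\kappa$ under $\uk$. So it suffices to show that $\delta$ always vanishes. Let $T\subseteq Q$ be simple. By \eqref{eq:inv0}, the braiding of $\Ss$ together with the additional component $\delta\colon T\ot S\to S\ot\unit$ is a half-braiding on $T\oplus\unit$. It defines an extension of $T$ by $\unit$ in the Drinfel'd center of $\Ss$, which is semisimple by \cite[Theorem 9.3.2]{EGNO}. A splitting $(\Id,f)\colon T\to T\oplus\unit$ satisfies $\delta+f\ot\Id_S=(\Id_S\ot f)\sigma_{T,S}$. The right-hand side equals $f\ot\Id_S$, so $\delta=0$ on $T$.
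\end{proof}

Such a category is finite exactly when $\uk$ is finite-dimensional and purely odd. Then $\uk$ is abelian and the associator is not deformed, in agreement with \cite{AEG,BoNi}.

A tensor category is \emph{pointed} if its simple objects are invertible, and then it has the Chevalley property. By \cite{JS}, semisimple pointed braided tensor categories correspond to abelian groups $\Lambda$ with a quadratic form $q\colon\Lambda\to\Bbbk^\times$. Let $\Lambda^\perp$ be the radical of the associated bicharacter. On it $q$ is a character with values $\pm1$, and the M\"uger center consists of the $\Lambda^\perp$-graded spaces with parity given by $q$.

\begin{corollary}\label{cor:pointed}
Pointed braided tensor categories are classified by the tuples $(\Lambda,q,\uk,\delta,\kappa)$, up to isomorphism, where
\begin{itemize}
\item $\Lambda$ is an abelian group with a quadratic form $q$;
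\item $\uk=\prod_{\lambda\in\Lambda^\perp}\uk_\lambda$ is an inverse limit of finite-dimensional nilpotent $\Lambda^\perp$-graded Lie superalgebras, with $\uk_\lambda$ of parity $q(\lambda)$;
\item $\delta\colon\Lambda\to\uk_0$ is an additive map with values in the center of $\uk$;
\item $\kappa\in\uk\,\hat\ot\,\uk$ is supersymmetric of degree zero and
\[
[x\ot1+1\ot x,\kappa]=\delta(\lambda)\ot x+x\ot\delta(\lambda)\qquad\text{for all }x\in\uk_\lambda.
\]
\end{itemize}
\end{corollary}

\begin{proof}
We grade $\uk$ so that $\uk_\lambda$ raises degrees by $\lambda$. On the simple object of degree $\lambda$, the morphism $\delta$ is an element $\delta(\lambda)\in\Hom(Q,\unit)=\uk_0$. Equations \eqref{eq:inv0} and \eqref{eq:inv1} say that $\delta$ is additive and central. Given this, \eqref{eq:t} is colinear if and only if it commutes with $x\ot1+1\ot x$ for all $x\in\uk_\lambda$, which is the displayed equation. By \cite{JS}, braided equivalences of the semisimple parts correspond up to isomorphism to isomorphisms of the pairs $(\Lambda,q)$. Now apply Theorem~\ref{thm:main}.
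\end{proof}

\begin{example}
Let $\zeta$ be a root of unity of odd order $m>1$, let $\Lambda=\mathbb Z$ and $q(n)=\zeta^{n^2}$. Then $\Lambda^\perp=m\mathbb Z$ and $q$ is trivial on it. Let $\uk$ be the Heisenberg algebra with $[x,y]=c$, where $x,y,c$ have degrees $m,-m,0$. The conditions of Corollary~\ref{cor:pointed} hold for $\kappa=x\ot y+y\ot x$ and $\delta(n)=\frac nmc$. The resulting category is neither finite nor quasisymmetric in the sense of \cite{EG}. The tensor $\kappa$ alone is not invariant, and $[t_{12},t_{23}]$ is a non-zero multiple of $x\wedge y\wedge c$. So both $\delta$ and the associator are needed.
\end{example}

\section{The Hopf algebra picture}\label{sec:hopf}

\subsection{Coquasitriangular Hopf algebras}
Let $(H_0,\Rr_0)$ be a cosemisimple coquasitriangular Hopf algebra and let $\Ss$ be its category of finite-dimensional comodules. For $B$ as above, $\Ss^B$ is the category of finite-dimensional comodules over the bosonization $H_0\ltimes B$, see \cite[Section 9.4]{Maj}. Its braiding is given by the pullback of $\Rr_0$ along the projection onto $H_0$, again denoted by $\Rr_0$. By \cite[Theorem 3.2]{ABSW}, radical Cartier structures on $\Ss^B$ are the Cartier infinitesimal $\Rr$-forms $\chi$ on $H_0\ltimes B$ which vanish on $H_0\ot H_0$. For these, the convolution series $e^\chi$ and $\Phi(\chi_{12},\chi_{23})$ are finite on each element.

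\begin{theorem}\label{thm:hopf}
Let $(H,\Rr)$ be a coquasitriangular Hopf algebra, of any dimension, whose coradical $H_0$ is a Hopf subalgebra, and let $\Rr_0$ be the restriction of $\Rr$ to $H_0$. Then there are $B$ and $\chi$ as above, a convolution invertible bilinear form $\Ff$ on $H_0\ltimes B$ and a coalgebra isomorphism $H\cong H_0\ltimes B$ under which
\begin{gather*}
m_H=\Ff*m*\Ff^{-1},\qquad\Rr=\Ff^{\mathrm{op}}*\Rr_0*e^{\chi}*\Ff^{-1},\\
\Ff_{12}*\Ff(m\ot\Id)=\Ff_{23}*\Ff(\Id\ot m)*\Phi(\chi_{12},\chi_{23}),
\end{gather*}
where $m$ is the product of $H_0\ltimes B$. If $H$ is cotriangular, then $\chi=0$ and $H$ is a $2$-cocycle twist of $H_0\ltimes B$.
\end{theorem}

\begin{proof}
The category of finite-dimensional $H$-comodules has the Chevalley property, so Theorem~\ref{thm:main} identifies it with some $(\Ss^B)_t$, compatibly with the inclusions of $\Ss$. This category now has two exact functors to vector spaces, the forgetful functor $\omega$ of $H$ and the forgetful functor $\omega'$ of $H_0\ltimes B$. They agree on $\Ss$. The dual of such a functor is represented by an injective ind-object, whose socle is determined by the dimensions assigned to the simple objects. So $\omega\cong\omega'$ as linear functors, and coalgebra reconstruction gives $H\cong H_0\ltimes B$.

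The monoidal structure of $\omega$ becomes a natural automorphism of $\omega'\ot\omega'$, i.e., the action of a convolution invertible form $\Ff^{-1}$. Its compatibility with the associativity constraint of $(\Ss^B)_t$ is the third equation. The first two are the product and the universal $\Rr$-form reconstructed from $\omega$. If $H$ is cotriangular, then $t=\frac12\log\Omega_u=0$.
\end{proof}

We do not classify the possible forms $\Ff$, i.e., the fiber functors. For $H_0=\Bbbk$ they correspond to classical $r$-matrices by \cite[Section 3]{EG}.

\subsection{Upper triangular solutions of the Yang-Baxter equation}
Let $V$ have a basis $v_1,\dots,v_N$ and let $\mathfrak b\subseteq\End(V)$ be the algebra of upper triangular matrices. Consider an invertible solution $R\in\mathfrak b\ot\mathfrak b$ of the quantum Yang-Baxter equation, and let $c$ be the composite of $R$ with the flip. The diagonal entries $q_{ij}$ of $R$ define a braiding of diagonal type $c^0(v_i\ot v_j)=q_{ij}v_j\ot v_i$. The link between such solutions and pointed bialgebras goes back to Radford \cite{Ra}. We show that their braid group representations are always quantizations of an infinitesimally braided vector space of diagonal type, in the sense of \cite[Section 4.1]{ABSW}.

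\begin{corollary}
There is $t\in\End(V\ot V)$, commuting with $c^0$, such that $(V,c^0,t)$ is an infinitesimally braided vector space and the $t_{ij}$ generate a nilpotent algebra on each $V^{\ot n}$. Moreover, for every $n$ the representation $\sigma_i\mapsto c_i$ of the braid group on $V^{\ot n}$ is isomorphic to
\[
\sigma_i\longmapsto\Phi_i^{-1}\,c^0_i\,e^{t_{i,i+1}}\,\Phi_i,\qquad\Phi_i:=\Phi(t_{1i}+\cdots+t_{i-1,i},\,t_{i,i+1}).
\]
\end{corollary}

\begin{proof}
The partial transposes of $R^{\pm1}$ are triangular for a suitable order of the basis and have non-zero diagonal entries. So they are invertible and $c$ is rigid. By \cite{Sch} there is a coquasitriangular Hopf algebra $(H,\Rr)$ which coacts on $V$, induces $c$, and is generated as an algebra by the matrix coefficients of $V$ and $V^*$. Let $T$ be the matrix of coefficients of $V$ and $S$ the antipode. Since $V^{**}\cong V$, the entries of $S(T)$ and of $S^{-1}(T)$ span the same space.

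The matrices $\Rr(h\ot T)$ and $\Rr(T\ot h)$ depend multiplicatively, respectively antimultiplicatively, on $h\in H$. They are upper triangular on generators because $R^{\pm1}\in\mathfrak b\ot\mathfrak b$, and hence for all $h$. Thus $\Rr$ descends to the quotient of $H$ by the Hopf ideal generated by the entries of $T$ below the diagonal. Over this quotient $V$ and $V^*$ have one-dimensional composition factors, so the quotient is pointed.

By Theorem~\ref{thm:main} its finite-dimensional comodules form a category $(\Ss^B)_t$. The object of $\Ss$ underlying $V$ is the direct sum of the composition factors of $V$, so its braiding is $c^0$. The assertions on $t=t_{V,V}$ follow from Lemma~\ref{lem:chords} and the fact that $t$ is radical. The displayed formula is the braid group action on the left-bracketed tensor power of $V$ in $(\Ss^B)_t$.
\end{proof}

\end{document}
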